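\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ql}{\overline{\Q}_{\ell}}
\newcommand{\Fl}{\overline{\F}_{\ell}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
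\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Flag}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\na}{\mathrm{na}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}

\title{Non-generic torsion classes and a Kummer criterion for some Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the mod $\ell$ cohomology of Kottwitz's simple Shimura varieties, of any rank and signature, by their cohomology in characteristic zero. The bound holds for each Hecke constituent separately and needs no genericity hypothesis. It comes from an inequality for perverse sheaves on $\Bun_{\G}$. As an application, we determine the integral cohomology at the maximal ideal of the trivial representation when $\ell$ satisfies a regularity condition of Kummer type: it is torsion free, and it is generated over $H^0$ by Chern classes.
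\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $\ell$. Caraiani and Scholze \cite{CS} discovered that the $\Z_\ell$-cohomology of compact unitary Shimura varieties is very simple at a generic maximal ideal of the Hecke algebra: it is torsion free and lives in the middle degree. Results of this kind are now approached through sheaves on the stack $\Bun_{\G}$ of Fargues and Scholze \cite{FS}.

At a non-generic maximal ideal, the same methods restrict the degrees in which cohomology can occur. They do not say how much torsion there is, or whether there is any. The extreme case is the maximal ideal of the trivial representation. It occurs in degree zero and in the top degree, so there is no range of degrees to restrict. In this paper we bound the torsion at every maximal ideal, and we compute the cohomology in the extreme case under an explicit arithmetic condition on $\ell$.

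\subsection{Main results}\label{ss:main}

Let $E=\cK E_0$ be a CM field, with $\cK$ imaginary quadratic and $E_0$ totally real of degree $f$. Let $B$ be a central division algebra of degree $n\geq 2$ over $E$ which remains a division algebra at some finite place. We consider a simple Shimura datum attached to $B$ in the sense of Kottwitz \cite{Kot}. Its group $\bG$ is the similitude group of an involution of the second kind on $B$. The signatures $(a_\tau,n-a_\tau)$ at the real places $\tau$ of $E_0$ are arbitrary, and we write $\mu$ for the Hodge cocharacter. The varieties $\Sh_K$ are smooth and projective of dimension $d=\sum_\tau a_\tau(n-a_\tau)$, which we assume to be positive. Their compact dual is
\[
\Flag\simeq\prod_\tau \mathrm{Gr}(a_\tau,n).
\]

We call a prime $p\neq 2,\ell$ \emph{good} if it splits in $\cK$, is inert in $E_0$, and $B$ is split above $p$. For $K^p\subset\bG(\A_f^p)$ compact open, let
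\[
\cH=\Z[K^p\backslash \bG(\A_f^p)/K^p]
\]
be the full Hecke algebra away from $p$. If $V$ is a finite dimensional $\cH$-module over $\Fl$, we write $[V]$ for its class in the Grothendieck group. If $V$ is a module over $\Ql$ with a stable lattice, $[V]$ is the class of its reduction. An inequality between classes means the inequality between the multiplicities of each simple module.

We write $H^*$ for the direct sum of the cohomology groups, without signs. Let $H^*_{\na}(\Sh_K,\Ql)$ be the part of the cohomology coming from automorphic representations which are not one-dimensional. If $K=K^pK_p$ and the pro-order of $K_p$ is prime to $\ell$, then cup product with the Chern classes of automorphic vector bundles defines a map (see \S\ref{ss:igusa})
\[
\Theta: H^0(\Sh_K,\Fl)\otimes H^*(\Flag,\Fl)\longrightarrow H^*(\Sh_K,\Fl).
\]

\begin{theorem}\label{thm:A}
Let $p$ be a good prime and let $K_p\subset\bG(\Q_p)$ be compact open. There are an integer $c$ and an open subgroup $K'_p\subset K_p$, depending only on $\ell$ and on $(\bG_{\Q_p},\mu,K_p)$, with the following property. Let $K^p$ be any neat level, and put $K=K^pK_p$ and $K'=K^pK'_p$.
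\begin{enumerate}
\item We have
\[
[H^*(\Sh_K,\Fl)]\ \leq\ c\,[H^*(\Sh_{K'},\Ql)].
\]
\item If the pro-order of $K_p$ is prime to $\ell$, then
\[
[\ker\Theta]+[\coker\Theta]\ \leq\ c\,[H^*_{\na}(\Sh_{K'},\Ql)].
\]
\end{enumerate}
\end{theorem}

The level at $\ell$ is arbitrary here, and so is $\ell$ itself. Part (2) says that every class which is not explained by the compact dual forces a congruence with an infinite dimensional automorphic representation.

Now let $K=K_SK^S$, where $S$ is a finite set of primes, $K_S$ is neat and $K^S$ is hyperspecial. Let $\TT$ be the spherical Hecke algebra over $\Z_\ell$ away from $S\cup\{\ell\}$. Let $\m_0\subset\TT$ be the maximal ideal of the trivial representation, that is, the kernel of the degree map $\TT\to\F_\ell$.

\begin{theorem}\label{thm:B}
Suppose that some prime is inert in $E_0$; for example, $E_0$ may be $\Q$, or cyclic, or of prime degree. Let $\ell\notin S$ be a prime with $\ell>nf+1$. Assume the following.
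\begin{enumerate}
\item[(R1)] The prime $\ell$ divides none of the orders of the finite groups
\[
\mathrm{K}_2(\OO_E),\ \mathrm{K}_4(\OO_E),\ \dotsc,\ \mathrm{K}_{2n-2}(\OO_E),
\]
or else $\ell$ does not divide the class number of $E(\zeta_\ell)$.
\item[(R2)] For every place $v$ of $E$ above $S$ and every $1\leq j\leq n$, we have $q_v^j\not\equiv 1 \pmod \ell$.
\end{enumerate}
Then cup product with Chern classes gives an isomorphism of graded rings
\[
H^0(\Sh_K,\Z_\ell)_{\m_0}\otimes_\Z H^*(\Flag,\Z)\ \xrightarrow{\ \sim\ }\ H^*(\Sh_K,\Z_\ell)_{\m_0}.
\]
In particular, $H^*(\Sh_K,\Z_\ell)_{\m_0}$ is torsion free and vanishes in odd degrees.
\end{theorem}

The excluded primes form a finite set which depends only on $E$, $n$ and $S$. It does not depend on the signature or on the depth of the level at $S$. Some hypothesis of regularity is necessary (remark \ref{rem:sharp}).

\subsection{Some ideas of the proof}

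The cohomology of a compact Shimura variety is obtained by applying a Hecke operator to a perverse sheaf $\cF$ on $\Bun_{\G}$ \cite{DHKZ}. The stalks of $\cF$ are the cohomology complexes of Igusa varieties. We do not know these complexes modulo $\ell$. We do know their Euler characteristics, because those are unaffected by torsion.

The first step is local (theorem \ref{thm:morse}). We show that the total cohomology of a perverse sheaf on $\Bun_{\G}$ is bounded linearly by finitely many Euler characteristics of its stalks. Perversity allows one to control all cohomology groups of a stalk except the top one by the more generic strata. The Euler characteristic then controls the top one. The constants are uniform because the functors involved are represented by compact objects.

The second step removes the one-dimensional automorphic representations. They give a local system on $\Bun_{\G}$ which is a perverse subquotient of $\cF$. What remains is again perverse, so the first step applies to it (theorem \ref{thm:relative}). Shin's formula \cite{Shin} expresses the Euler characteristics of the remainder through $H^*_{\na}$, and theorem \ref{thm:A} follows.

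For theorem \ref{thm:B}, it remains to exclude congruences between the trivial representation and infinite dimensional ones. By the method of Ribet \cite{Rib}, such a congruence would give an everywhere unramified extension between two powers of the cyclotomic character. Condition (R1) forbids this.

The first step is modelled on the classical fact that a perverse sheaf on a complex variety is bounded by its characteristic cycle. It also refines an argument in \cite[\S 6]{CS}, where perversity on a minimal Newton stratum shows that a mod $\ell$ eigensystem appears in the Euler characteristic of some Igusa variety.

\subsection{Some applications}

\mbox{}\smallskip

\noindent\textit{Counting and lifting torsion classes.}
Theorem \ref{thm:A}(1) and the universal coefficient theorem give the following.

\begin{corollary}\label{cor:count}
Keep the notation of theorem \ref{thm:A}.
\begin{enumerate}
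\item Every simple $\cH$-module occurring in $H^*(\Sh_K,\Fl)$ occurs in the reduction of $(\pi^p)^{K^p}$ for some $\pi$ contributing to $H^*(\Sh_{K'},\Ql)$.
\item Let $\m$ be a maximal ideal of a spherical Hecke algebra over $\Z_\ell$ away from $p$. The torsion subgroup of $H^*(\Sh_K,\Z_\ell)_\m$ can be generated by $c\cdot\operatorname{rank} H^*(\Sh_{K'},\Z_\ell)_\m$ elements.
\end{enumerate}
\end{corollary}

\noindent\textit{Ball quotients.}
For $E=\Q(i)$ and $E=\Q(\sqrt{-3})$, the group $\mathrm{K}_2(\OO_E)$ is trivial \cite{Tate}, and $\mathrm{K}_4(\OO_E)$ has no $\ell$-torsion for $\ell\geq5$ \cite{DGGHSY}. Hence (R1) is automatic in the next statement.

\begin{corollary}
Let $E$ be one of these two fields and let $n=3$, so that the components of $\Sh_K$ are compact quotients of the complex $2$-ball. Let $\ell\geq 5$ be a prime outside $S$ satisfying \textup{(R2)}. Then
\[
H^*(\Sh_K,\Z_\ell)_{\m_0}\simeq H^0(\Sh_K,\Z_\ell)_{\m_0}\otimes H^*(\mathbb{P}^2,\Z).
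\]
\end{corollary}

\noindent\textit{Relation with torsion vanishing.}
After \cite{CS}, the generic part of the cohomology was treated in \cite{Ko,HL,DHKZ,YZ}, and in \cite{Ng}, which was our starting point. Torsion freeness for coefficients of sufficiently regular weight is due to Lan and Suh \cite{LS}. For non-generic maximal ideals, bounds on the degrees are proved in \cite{Boy19,CT} and \cite[\S 8.2]{Ng}, and conjectured in \cite{KS}.

The closest results to ours are those of Boyer \cite{Boy1,Boy2}. He shows, for the Harris--Taylor signature, that torsion classes give rise to automorphic congruences. We know of no earlier bound on multiplicities as in theorem \ref{thm:A}, and of no earlier computation of the integral cohomology at $\m_0$ in arbitrary rank.

We do not determine the torsion at irregular primes. At maximal ideals which lift to infinite dimensional representations we obtain only an upper bound, and the constant $c$ is not explicit. The prime $p$ is taken inert in $E_0$ only in order to quote \cite{Shin}.

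\section*{Notation}
\begin{itemize}
\item $p$ and $\ell$ are distinct primes and $\Lambda=\Fl$. We fix isomorphisms $\Ql\simeq\C\simeq\C_p$. Cohomology of varieties is geometric, and its Tate twists are ignored.
\item $\G$ is a connected reductive group over $\Q_p$ and $\T=\G/\G^{\mathrm{der}}$.
\item For $b$ in the Kottwitz set $B(\G)$, the group $\G_b$ is its $\sigma$-centralizer, and $d_b=\langle 2\rho,\nu_b\rangle$. This is a non-negative integer which vanishes exactly when $b$ is basic.
\item For a ring $\cH$, we let $R(\cH)$ be the Grothendieck group of $\cH\otimes\Lambda$-modules of finite dimension over $\Lambda$. If $x=\sum n_\sigma[\sigma]$ with the $\sigma$ simple and distinct, then $|x|=\sum|n_\sigma|[\sigma]$.
\item For a map $u$ of such modules, $\delta(u)=[\ker u]+[\coker u]$.
\item $\Gamma_L$ is the absolute Galois group of a field $L$. The $\ell$-adic cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and $\omega$ is its reduction. The residue field at a finite place $v$ has $q_v$ elements.
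\end{itemize}

\section{Generalities on \texorpdfstring{$\Bun_{\G}$}{BunG}}

\subsection{Compact objects and Hecke operators}

The stack $\Bun_{\G}$ is cohomologically smooth of dimension $0$. It has a stratum $i_b:\Bun_{\G}^b\to\Bun_{\G}$ for each $b\in B(\G)$. This stratum is cohomologically smooth of dimension $-d_b$, and $\D(\Bun^b_{\G},\Lambda)$ is the derived category of smooth representations of $\G_b(\Q_p)$ \cite[Chapters III--V]{FS}.

Fix a minuscule cocharacter $\mu$. Let $\Flag$ be the flag variety over $\C_p$ which parametrizes the modifications of type $\mu$ of the trivial bundle, and put
\[
N=\dim H^*(\Flag,\Lambda).
\]
The image of the Beauville--Laszlo map $\BL:\Flag\to\Bun_{\G}$ is an open substack $U$ with finitely many points. Exactly one of them, $b_0$, is basic.

For each $b\in|U|$ we fix a compact open subgroup $J^0_b\subset\G_b(\Q_p)$. By a \emph{pair} we mean $(b,J)$, where $b\in|U|$ and $J\subset J^0_b$ is an open pro-$p$ subgroup.

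\begin{theorem}[{\cite[\S V.4, Theorem V.7.1]{FS}}]\label{thm:FS}
Let $V\subset U$ be open.
\begin{enumerate}
\item For each pair $(b,J)$ with $b\in|V|$, there is a compact object $P_{b,J}$ of $\D(V,\Lambda)$ with $R\Hom(P_{b,J},A)=(i_b^*A)^J$. These objects generate $\D(V,\Lambda)$.
\item Restriction to a smaller open substack preserves compact objects.
\item An object $A$ is universally locally acyclic \textup{(ULA)} if and only if each $(i_b^*A)^J$ has finite dimensional total cohomology.
\end{enumerate}
\end{theorem}

By (1), each compact object of $\D(V,\Lambda)$ is obtained from finitely many $P_{b,J}$ by shifts, cones and direct summands. Hence $A$ is ULA if and only if $R\Hom(P,A)$ has finite dimensional total cohomology for all compact $P$.

For $A\in\D(U,\Lambda)$, we consider the complex of smooth $\G(\Q_p)$-representations
\[
\Phi(A)=R\Gamma(\Flag,\BL^*A).
\]

\begin{lemma}\label{lem:Phi}
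Let $K_p\subset\G(\Q_p)$ be compact open, of pro-order prime to $\ell$. There is a compact object $P_{K_p}\in\D(U,\Lambda)$ with $\Phi(A)^{K_p}=R\Hom(P_{K_p},A)$.
\end{lemma}

\begin{proof}
Let $j:U\to\Bun_{\G}$ be the inclusion. Up to a shift, $\Phi(A)$ is $i_1^*T_\mu(j_*A)$, where $T_\mu$ is the Hecke operator. The left adjoint of $T_\mu$ is the Hecke operator $T_\mu^\vee$ of the dual representation, and it preserves compact objects \cite[Theorem IX.2.2]{FS}. So we may take for $P_{K_p}$ a shift of $j^*T_\mu^\vee\, i_{1!}\,\text{$c$-Ind}_{K_p}^{\G(\Q_p)}\Lambda$.
\end{proof}

\subsection{Perverse sheaves}

The perverse $t$-structure on $\D(U,\Lambda)$ is obtained by gluing along the finitely many strata; see \cite[\S 1.4]{BBD} and \cite{HL}. An object $A$ is perverse when, for every $b$,
\[
H^i(i_b^*A)=0\ \text{ for } i>d_b,\qquad H^i(i_b^!A)=0\ \text{ for } i<d_b.
\]

\begin{lemma}\label{lem:ULA}
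Perverse truncation preserves ULA objects. In particular, the kernel, image and cokernel of a map between ULA perverse sheaves on $U$ are ULA.
\end{lemma}

\begin{proof}
Let $j$ be an inclusion between open substacks of $U$, with closed complement $i$. The functors $j^*$, $j_!$ and $i_*i^*$ preserve ULA objects by theorem \ref{thm:FS}(3). So does $j_*$, since $R\Hom(P,j_*A)=R\Hom(j^*P,A)$ and $j^*$ preserves compact objects. The excision triangle then gives the same for $i_*i^!$. On a single stratum, truncation preserves the condition of theorem \ref{thm:FS}(3), because taking $J$-invariants is exact. The glued truncation functors are built from these functors by finitely many cones \cite[1.4.10]{BBD}.
\end{proof}

\section{An inequality for perverse sheaves}\label{s:local}

In this section we fix a compact open subgroup $K_p\subset\G(\Q_p)$ of pro-order prime to $\ell$. Let $\cH$ be any ring. An \emph{$\cH$-sheaf} is a ULA perverse sheaf $A$ on $U$ together with a ring homomorphism $\cH\to\End(A)$. For a compact object $P$ and a pair $(b,J)$, we define elements of $R(\cH)$ by
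\[
\|A\|_P=\sum_i[\Hom(P,A[i])],\qquad \chi_{b,J}(A)=\sum_i(-1)^i[H^i(i_b^*A)^J].
\]
We abbreviate $\|A\|_{P_{b,J}}$ to $\|A\|_{b,J}$.

\subsection{Bounding cohomology by Euler characteristics}

\begin{lemma}\label{lem:thick}
Let $j:V\to U$ be an open immersion and let $P\in\D(V,\Lambda)$ be compact. There are an integer $c$ and a finite set $I$ of pairs $(b,J)$ with $b\in|V|$ such that, for all $\cH$ and all $\cH$-sheaves $A$,
\[
\sum_i[\Hom(P,j^*A[i])]\leq c\sum_{(b,J)\in I}\|A\|_{b,J}.
\]
\end{lemma}

\begin{proof}
This is clear when $P=P_{b,J}$. The left hand side is unchanged when $P$ is shifted, and it can only decrease when $P$ is replaced by a direct summand. It is subadditive in distinguished triangles, because the long exact sequence is $\cH$-equivariant. We conclude by theorem \ref{thm:FS}(1).
\end{proof}

\begin{theorem}\label{thm:morse}
There are an integer $c$ and a finite set $I$ of pairs such that, for all $\cH$ and all $\cH$-sheaves $A$,
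\[
[H^*(\Phi(A))^{K_p}]\leq c\sum_{(b,J)\in I}|\chi_{b,J}(A)|.
\]
\end{theorem}

\begin{proof}
By lemmas \ref{lem:Phi} and \ref{lem:thick}, it is enough to bound each $\|A\|_{b,J}$ by an expression of the same form as the right hand side. We use induction on the number of generizations of $b$.

Let $j:V\to U$ be the open substack whose points are the generizations of $b$ other than $b$ itself. It may be empty. The set $|V|\cup\{b\}$ is open and $b$ is closed in it, so there is a distinguished triangle
\[
i_b^!A\longrightarrow i_b^*A\longrightarrow i_b^*j_*j^*A.
\]
Put $h^i=[H^i(i_b^*A)^J]$. For $i<d_b$ we have $H^i(i_b^!A)=0$, and hence an $\cH$-equivariant injection
\[
H^i(i_b^*A)^J\hookrightarrow H^i(i_b^*j_*j^*A)^J=\Hom(j^*P_{b,J},j^*A[i]).
\]
The object $j^*P_{b,J}$ is compact. Lemma \ref{lem:thick} gives an integer $c'$ and a finite set $I'$ of pairs lying over $V$, both independent of $\cH$ and $A$, such that
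\[
\sum_{i<d_b}h^i\leq c'\sum_{(b',J')\in I'}\|A\|_{b',J'}.
\]
For $i>d_b$ we have $h^i=0$. Therefore $h^{d_b}\leq|\chi_{b,J}(A)|+\sum_{i<d_b}h^i$, and
\[
\|A\|_{b,J}\leq|\chi_{b,J}(A)|+2c'\sum_{(b',J')\in I'}\|A\|_{b',J'}.
\]
Each $b'$ has fewer generizations than $b$, so the induction hypothesis applies to the last sum.
\end{proof}

\subsection{Removing a local system}

The map $\Bun_{\G}\to\Bun_{\T}$ sends $U$ to one connected component, which is isomorphic to $[*/\T(\Q_p)]$. For an admissible representation $M$ of $\T(\Q_p)$ over $\Lambda$, let $\cL_M$ be the pullback of $M$ to $U$. Its stalk at $b$ is $M$, placed in degree $0$, with $\G_b(\Q_p)$ acting through the natural map to $\T(\Q_p)$. Let $j_0:\Bun_{\G}^{b_0}\to U$ be the open immersion.

\begin{lemma}\label{lem:IC}
The sheaf $\cL_M$ is perverse, and $\cL_M\simeq j_{0!*}M$.
\end{lemma}

\begin{proof}
By smoothness, $i_b^!\Lambda$ is concentrated in degree $2d_b$. The same then holds for $i_b^!\cL_M$ if $M$ is a character, and by d\'evissage if $M$ has finite dimension. In general, decomposing $M$ under an open pro-$p$ subgroup of $\T(\Q_p)$ writes it as a direct sum of finite dimensional representations. The functor $i_b^!$ commutes with direct sums, by the excision triangle and theorem \ref{thm:FS}(2). So $i_b^*\cL_M$ lies in degree $0$ and $i_b^!\cL_M$ lies in degree $2d_b$.

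For $b\neq b_0$ we have $0<d_b<2d_b$. These strict inequalities characterize the intermediate extension \cite[1.4.24]{BBD}.
\end{proof}

The group $\G(\Q_p)$ acts trivially on $H^*(\Flag,\Lambda)$. Cup product therefore defines a map
\[
\Theta_A:H^0(\Phi(A))^{K_p}\otimes H^*(\Flag,\Lambda)\longrightarrow H^*(\Phi(A))^{K_p},
\]
which is natural in $A$.

\begin{theorem}\label{thm:relative}
There are an integer $c$ and a finite set $I$ of pairs with the following property. Let $A$ be an $\cH$-sheaf. Let $M$ be an admissible representation of $\T(\Q_p)$ with a commuting action of $\cH$, and suppose that there is an injection $M\to j_0^*A$ which is equivariant for $\G_{b_0}(\Q_p)$ and $\cH$. Then
\[
\delta(\Theta_A)\leq c\sum_{(b,J)\in I}\big|\chi_{b,J}(A)-[M^J]\big|.
\]
\end{theorem}

\begin{proof}
\textbf{Step 1:} $\cL_M$ is a subquotient of $A$.

Let $A_2\subset A$ be the image of the map ${}^pH^0(j_{0!}M)\to A$ given by adjunction. Then $j_0^*A_2=M$. The natural map $A_2\to{}^pH^0(j_{0*}M)$ has the same image as ${}^pH^0(j_{0!}M)\to{}^pH^0(j_{0*}M)$. This image is $\cL_M$ by lemma \ref{lem:IC}. Let $A_1$ be the kernel of $A_2\to\cL_M$.

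These constructions are functorial, so they are compatible with $\cH$. By lemma \ref{lem:ULA},
\[
Q=A_1\oplus A/A_2
\]
is an $\cH$-sheaf. Additivity of Euler characteristics gives $\chi_{b,J}(Q)=\chi_{b,J}(A)-[M^J]$.

\smallskip
\textbf{Step 2:} $\Theta_{\cL_M}$ is an isomorphism.

The $\T$-bundle induced by a point of $\Flag$ is the unique modification of the trivial $\T$-bundle of the given type. Thus the composite $\Flag\to U\to[*/\T(\Q_p)]$ factors through $\mathrm{Spd}\,\C_p$. It follows that $\BL^*\cL_M$ is constant, and that $H^*(\Phi(\cL_M))=M\otimes H^*(\Flag,\Lambda)$.

\smallskip
\textbf{Step 3:} Conclusion.

For composable maps $u$ and $v$, each of $\delta(u)$, $\delta(v)$, $\delta(vu)$ is at most the sum of the other two. This follows from the six term exact sequence of kernels and cokernels.

Consider the maps $A\leftarrow A_2\to\cL_M$, whose cones are $A/A_2$ and $A_1[1]$. On the targets of the maps $\Theta$ they induce two maps whose values of $\delta$ add up to $[H^*(\Phi(Q))^{K_p}]$. On the sources, the corresponding sum is at most $N$ times this class. Since $\delta(\Theta_{\cL_M})=0$, we obtain
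\[
\delta(\Theta_A)\leq (N+1)\,[H^*(\Phi(Q))^{K_p}].
\]
It remains to apply theorem \ref{thm:morse} to $Q$.
\end{proof}

\section{Torsion classes in the cohomology of Shimura varieties}

\subsection{Shimura varieties of Hodge type and Igusa varieties}\label{ss:igusa}

In this subsection, $\bG$ belongs to any Shimura datum of Hodge type whose Shimura varieties are compact. We assume that $p>2$ and that $\G=\bG_{\Q_p}$ is unramified. We normalize $\mu$ so that $\Flag$ is the target of the Hodge--Tate period map $\pi_{\HT}$. Let $K^p$ be neat, and let $\cH$ be the Hecke algebra of level $K^p$, as in \S\ref{ss:main}.

For $b\in|U|$, let $\Ig^b$ be the perfect Igusa variety of level $K^p$. It is a torsor over a central leaf under a compact open subgroup of $\G_b(\Q_p)$, which we take as $J_b^0$. This subgroup depends only on local choices. For a pair $(b,J)$, the quotient $\Ig^b_J$ is the perfection of a smooth variety of dimension $d_b$ over $\overline{\F}_p$.

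\begin{theorem}[{Daniels--van Hoften--Kim--Zhang, \cite[\S\S 8.4--8.6]{DHKZ}}]\label{thm:DHKZ}
Let $\cF\in\D(U,\Lambda)$ be the direct image of the constant sheaf on the Igusa stack of level $K^p$. Then:
\begin{enumerate}
\item $\cF$ is ULA and perverse;
\item $\BL^*\cF\simeq R\pi_{\HT*}\Lambda$, and $\Phi(\cF)\simeq\varinjlim_{K_p}R\Gamma(\Sh_{K^pK_p},\Lambda)$;
\item $i_b^*\cF\simeq R\Gamma(\Ig^b,\Lambda)$ for all $b\in|U|$.
\end{enumerate}
\end{theorem}

The Hecke correspondences away from $p$ act on the Igusa stack over $U$. They make $\cF$ an $\cH$-sheaf, and the base change isomorphisms in (2) and (3) are $\cH$-equivariant. By the universal coefficient theorem, the torsion in $H^*(\Ig^b_J,\Z_\ell)$ cancels in the Euler characteristic. Hence
\begin{equation}\label{eq:euler}
\chi_{b,J}(\cF)=\sum_i(-1)^i[H^i(\Ig^b_J,\Ql)].
\end{equation}

Let $K=K^pK_p$, with $K_p$ of pro-order prime to $\ell$. Then $H^*(\Phi(\cF))^{K_p}=H^*(\Sh_K,\Lambda)$, and theorem \ref{thm:morse} has the following consequence.

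\begin{corollary}
There are an integer $c$ and a finite set $I$ of pairs, independent of $K^p$, such that
\[
[H^*(\Sh_K,\Fl)]\leq c\sum_{(b,J)\in I}\Big|\sum_i(-1)^i[H^i(\Ig^b_J,\Ql)]\Big|.
\]
\end{corollary}

We put $\Theta=\Theta_{\cF}$. By theorem \ref{thm:DHKZ}(2), it is given by $x\otimes y\mapsto x\cup\pi_{\HT}^*(y)$. Each representation of the centralizer of $\mu$ defines a homogeneous vector bundle on $\Flag$ and an automorphic vector bundle on $\Sh_K$. Their pullbacks to infinite level at $p$ are isomorphic \cite[Theorem 2.1.3]{CS}. So $\pi_{\HT}^*$ sends the Chern classes of the first bundle to those of the second. When $\Flag$ is a product of Grassmannians, these classes generate $H^*(\Flag,\Z)$, and $\Theta$ is the map described in the introduction.

\subsection{Simple Shimura varieties}

From now on we are in the setting of \S\ref{ss:main}, and $p$ is good. Thus $\G(\Q_p)=\Q_p^\times\times\GL_n(F)$, where $F/\Q_p$ is unramified of degree $f$. Write
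\[
\sum_i(-1)^i\varinjlim_K H^i(\Sh_K,\Ql)=\sum_\pi a(\pi)\,\pi,
\]
where $\pi$ runs over the finite parts of cohomological automorphic representations. By Poincar\'e duality, $a(\pi^\vee)=a(\pi)$.

Let $\mathrm{M}_b$ be the Levi subgroup of $\G$ of which $\G_b$ is an inner form. Shin defines a map $\Red^b$ from virtual representations of $\G(\Q_p)$ to virtual representations of $\G_b(\Q_p)$. It is the composite of a Jacquet functor to $\mathrm{M}_b$, a twist by an unramified character, and Badulescu's Jacquet--Langlands map \cite{Bad}, multiplied by the Kottwitz sign of $\G_b$. With this sign, a character of $\T(\Q_p)$, viewed on $\G(\Q_p)$, is sent to an unramified twist of the same character viewed on $\G_b(\Q_p)$.

\begin{theorem}[{Shin, \cite[Theorem 6.7]{Shin}}]\label{thm:Shin}
In the Grothendieck group of admissible representations of $\bG(\A_f^p)\times\G_b(\Q_p)$, we have
\[
\sum_i(-1)^i\varinjlim_{K^p,J}H^i_c(\Ig^b_J,\Ql)=\frac1N\sum_\pi a(\pi)\;\pi^p\otimes\Red^b(\pi_p).
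\]
\end{theorem}

Both sides are written here with plain alternating sums. We have also divided both by the number of copies of the Shimura variety in the PEL moduli space.

For a pair $(b,J)$ and an irreducible representation $\sigma$ of $\G(\Q_p)$, put
\[
r_{b,J}(\sigma)=\dim\Red^b(\sigma^\vee)^J\in\Z.
\]

\begin{lemma}\label{lem:red}
For each pair $(b,J)$, there are a constant $c$ and a compact open subgroup $K'_p\subset\G(\Q_p)$ such that $|r_{b,J}(\sigma)|\leq c\dim\sigma^{K'_p}$ for every irreducible unitary $\sigma$.
\end{lemma}

\begin{proof}
The dimension of the $J$-invariants is the trace of a test function on $\G_b(\Q_p)$. The Jacquet--Langlands map is dual, up to sign, to the transfer of test functions \cite{Bad}. The composite of a trace form with a Jacquet functor is again a trace form, by the trace Paley--Wiener theorem \cite{BDK}. So there is $\varphi\in C_c^\infty(\G(\Q_p))$ with $r_{b,J}(\sigma)=\tr\sigma^\vee(\varphi)$ for all $\sigma$.

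Choose $K'_p$ such that $\varphi$ is bi-invariant under it. If $\sigma$ is unitary, then $\sigma^\vee(\varphi)$ has rank at most $\dim\sigma^{K'_p}$ and operator norm at most $\|\varphi\|_{L^1}$.
\end{proof}

Theorem \ref{thm:Shin}, Poincar\'e duality on $\Ig^b_J$ and \eqref{eq:euler} give
\begin{equation}\label{eq:shin}
\chi_{b,J}(\cF)=\frac1N\sum_\pi a(\pi)\,r_{b,J}(\pi_p)\,[(\pi^p)^{K^p}].
\end{equation}
Each $\pi_p$ is unitary, so the sum is finite by lemma \ref{lem:red}. The modules $(\pi^p)^{K^p}$ have stable lattices, since they occur in the cohomology of Shimura varieties.

\begin{proof}[Proof of theorem \ref{thm:A}]
\textbf{Step 1:} The one-dimensional representations.

Let $\bT=\bG/\bG^{\mathrm{der}}$, and let $\bT(\Q)^+$ be the set of rational points in the identity component of $\bT(\R)$. Put
\[
Y=\bT(\Q)^+\backslash\bT(\A_f)/K^p,
\]
where $K^p$ acts through its image. As $\bG^{\mathrm{der}}$ is simply connected, $Y$ is the set of connected components of the Shimura variety of level $K^p$. By Matsushima's formula, the one-dimensional $\pi$ which occur in the cohomology and are trivial on $K^p$ are the smooth characters of $Y$. Each of them has multiplicity space $H^*(\Flag,\Ql)$, so $a(\pi)=N$. For such a $\pi$, the integer $r_{b,J}(\pi_p)$ is $1$ if $\pi_p$ is trivial on the image of $J$ in $\T(\Q_p)$, and $0$ otherwise.

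Let $M$ be the space of locally constant functions $Y\to\Lambda$. It is an admissible representation of $\T(\Q_p)$ with an action of $\cH$. By what we have just said, the one-dimensional $\pi$ contribute exactly $[M^J]$ to \eqref{eq:shin}.

The basic Igusa variety is the profinite set
\[
\Ig^{b_0}=\bI(\Q)\backslash\bI(\A_f)/K^p,
\]
by the uniformization theorem \cite[Theorem 6.30]{RZ}. Here $\bI$ is an inner form of $\bG$ with $\bI(\A_f)=\bG(\A_f^p)\times\G_{b_0}(\Q_p)$, and $\bI(\R)$ is connected and compact modulo its center. The map $\bI\to\bT$ induces a surjection $\Ig^{b_0}\to Y$. Pullback of functions gives an equivariant injection $M\to j_0^*\cF$.

\smallskip
\textbf{Step 2:} Proof of (2).

Apply theorem \ref{thm:relative} to $\cF$ and $M$. Choose $K'_p\subset K_p$ small enough for lemma \ref{lem:red} to hold for all pairs in the finite set $I$. By \eqref{eq:shin} and Step 1, there is an integer $c$, depending only on $\ell$ and the local data, such that
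\[
\delta(\Theta)\leq c\sum_{\dim\pi>1}|a(\pi)|\,\dim\pi_p^{K'_p}\;[(\pi^p)^{K^p}].
\]
The integer $|a(\pi)|$ is at most the total multiplicity of $\pi$ in the cohomology. So the right hand side is at most $c\,[H^*_{\na}(\Sh_{K'},\Ql)]$.

\smallskip
\textbf{Step 3:} Proof of (1).

Suppose first that the pro-order of $K_p$ is prime to $\ell$. Then
\[
[H^*(\Sh_K,\Lambda)]\leq N\,[H^0(\Sh_K,\Lambda)]+\delta(\Theta),
\]
and $[H^0(\Sh_K,\Lambda)]\leq[H^0(\Sh_{K'},\Ql)]$. So (1) follows from (2), after increasing $c$.

In general, choose a normal open pro-$p$ subgroup $K_p^1\subset K_p$, with quotient $\Delta$, and consider the Hochschild--Serre spectral sequence. By the bar resolution, its term $H^s(\Delta,H^t(\Sh_{K^pK_p^1},\Lambda))$ is an $\cH$-subquotient of a sum of $|\Delta|^s$ copies of $H^t(\Sh_{K^pK_p^1},\Lambda)$. Only terms with $s\leq 2d$ contribute to the abutment. Thus the statement for $K_p^1$ implies the statement for $K_p$.
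\end{proof}

\subsection{Integral coefficients}

Let $\Sigma$ be a finite set of primes containing $p$, outside which $K^p$ is hyperspecial. Let $\TT^\Sigma$ be the spherical Hecke algebra over $\Z_\ell$ away from $\Sigma\cup\{\ell\}$, and let $\m$ be a maximal ideal of it containing $\ell$. We say that $\pi$ \emph{lifts} $\m$ if it occurs in $H^*(\Sh_{K^pK'_p},\Z_\ell)_\m\otimes\Ql$ for some $K'_p$.

\begin{proposition}\label{prop:integral}
Suppose that every $\pi$ which lifts $\m$ is one-dimensional. Let $K=K^pK_p$, with $K_p$ of pro-order prime to $\ell$. Then cup product with Chern classes gives an isomorphism
\[
H^0(\Sh_K,\Z_\ell)_\m\otimes_\Z H^*(\Flag,\Z)\xrightarrow{\ \sim\ }H^*(\Sh_K,\Z_\ell)_\m.
\]
\end{proposition}

\begin{proof}
By theorem \ref{thm:A}(2), the map $\Theta$ becomes an isomorphism after localizing at $\m$. In particular, $H^*(\Sh_K,\F_\ell)_\m$ vanishes in odd degrees. Torsion in integral cohomology contributes to two consecutive degrees modulo $\ell$. Hence $H^*(\Sh_K,\Z_\ell)_\m$ is torsion free, and its reduction is $H^*(\Sh_K,\F_\ell)_\m$.

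Cup product with the Chern classes of automorphic vector bundles commutes with the Hecke operators. With rational coefficients, these classes satisfy all relations which hold in $H^*(\Flag,\Z)$, by Hirzebruch's proportionality principle. So the torsion free group $H^*(\Sh_K,\Z_\ell)_\m$ is a module over $H^*(\Flag,\Z)$, and the map in the statement is well defined. It is a map of finite free $\Z_\ell$-modules whose base change to $\Lambda$ is the localization of $\Theta$. It is therefore an isomorphism.
\end{proof}

\section{The maximal ideal of the trivial representation}

In this section we assume the hypotheses of theorem \ref{thm:B}. Since $\ell\notin S$, the prime $\ell$ is unramified in $E$.

\subsection{The auxiliary prime}\label{ss:aux}

Let $\widetilde E_0$ be the Galois closure of $E_0$ over $\Q$. The field $\widetilde E_0$ is totally real, $\cK$ is imaginary, and their compositum is unramified at $\ell$. So $\widetilde E_0$, $\cK$ and $\Q(\zeta_\ell)$ are linearly disjoint. By hypothesis, $\mathrm{Gal}(\widetilde E_0/\Q)$ contains an $f$-cycle. Chebotarev's theorem then gives a good prime $p\notin S$ which is a primitive root modulo $\ell$.

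The order of $p^f$ modulo $\ell$ is at least $(\ell-1)/f$, which is greater than $n$. Thus (R2) holds for
\[
\Sigma=S\cup\{p\},
\]
and the hyperspecial subgroup $K_p$ has pro-order prime to $\ell$. We put $\m=\m_0\cap\TT^\Sigma$.

\subsection{Galois representations}

\begin{theorem}\label{thm:galois}
Suppose that $\pi$ occurs in $H^*(\Sh_{K^pK'_p},\Ql)$ for some $K'_p$. There is a continuous semisimple representation $\rho_\pi:\Gamma_E\to\GL_n(\Ql)$ with the following properties.
\begin{enumerate}
\item It is unramified outside $\Sigma\cup\{\ell\}$.
\item It is crystalline at each $v\mid\ell$, with Hodge--Tate weights $0,1,\dotsc,n-1$ for each embedding.
\item If $w$ lies above a prime outside $\Sigma\cup\{\ell\}$ which splits in $\cK$, then the eigenvalues of $\rho_\pi(\mathrm{Frob}_w)$ are the Satake parameters of the representation $\pi_w$ of $\GL_n(E_w)$. The normalization is such that the trivial representation corresponds to $1\oplus\varepsilon\oplus\dotsb\oplus\varepsilon^{n-1}$.
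\end{enumerate}
\end{theorem}

This is a combination of known results. The base change of $\pi$ to $E$ exists by \cite[Th\'eor\`eme A.5.2]{CL}; see \cite[Theorem VI.2.1]{HT} and \cite{CH} for similitude groups. It is unramified wherever $\pi$ has hyperspecial level (compare \cite[Proposition 3.3.1]{CHT}). By \cite{Bad2} and \cite{MW}, it corresponds to a sum of twists of one polarizable regular algebraic cuspidal representation. To the latter one applies \cite[Theorem 2.1.1]{BLGGT}.

We shall also use Fontaine--Laffaille theory \cite{FL} at a place $v\mid\ell$, in the range of weights $[0,n-1]$. It applies because $E_v/\Q_\ell$ is unramified and $n-1\leq\ell-2$.

\begin{lemma}\label{lem:FL}
Let $\rho$ be a crystalline representation of $\Gamma_{E_v}$ with weights in $[0,n-1]$, and let $0\leq i\leq n-1$.
\begin{enumerate}
\item If $\rho$ is a character with reduction $\omega^i$, then $\rho\varepsilon^{-i}$ is unramified.
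\item Let $i<j\leq n-1$. An extension $0\to\omega^i\to W\to\omega^j\to0$ which is a subquotient of the reduction of a lattice in $\rho$ is split.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fontaine--Laffaille functor is exact and fully faithful, and its image is closed under subquotients. The module corresponding to $\omega^i$ has weight $i$ at each embedding. In (1), it follows that all weights of $\rho$ equal $i$. So $\rho\varepsilon^{-i}$ is crystalline of weight zero, hence unramified.

For (2), consider two Fontaine--Laffaille modules of rank one. The difference $\dim\Ext^1-\dim\Hom$ is the number of embeddings at which the weight of the subrepresentation exceeds that of the quotient \cite[\S 2.4.1]{CHT}. Here this number is zero. There are no non-zero homomorphisms, since $\omega^i\neq\omega^j$ on inertia. So $\Ext^1$ vanishes.
\end{proof}

\subsection{Absence of congruences}

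\begin{lemma}\label{lem:selmer}
Let $1\leq k\leq n-1$. Let $x\in H^1(E,\F_\ell(-k))$ be unramified outside $\Sigma\cup\{\ell\}$ and trivial at the places above $\ell$. Then $x=0$.
\end{lemma}

\begin{proof}
Let $v$ lie above $\Sigma$. By the local Euler characteristic formula, local duality and (R2),
\[
\dim H^1(E_v,\F_\ell(-k))=\dim H^0(E_v,\F_\ell(-k))+\dim H^0(E_v,\F_\ell(k+1))=0.
\]
So $x$ lies in the kernel of
\[
H^1(\OO_E[1/\ell],\F_\ell(-k))\longrightarrow\bigoplus_{v\mid\ell}H^1(E_v,\F_\ell(-k)).
\]

By Poitou--Tate duality, this kernel is dual to a subgroup of
\[
H^2(\OO_E[1/\ell],\F_\ell(k+1))=H^2(\OO_E[1/\ell],\Z_\ell(k+1))/\ell.
\]
This group is a quotient of $\mathrm{K}_{2k}(\OO_E)/\ell$, by the theorem of Soul\'e and Dwyer--Friedlander \cite{Sou,DF}. This settles the first case of (R1).

In the second case, restrict $x$ to $E(\zeta_\ell)$. We obtain an everywhere unramified homomorphism to $\F_\ell$, which must vanish. The restriction map is injective because $[E(\zeta_\ell):E]$ is prime to $\ell$.
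\end{proof}

\begin{proposition}\label{prop:nocong}
Every $\pi$ which lifts $\m$ is one-dimensional.
\end{proposition}

\begin{proof}
The places in theorem \ref{thm:galois}(3) have density one. By the theorems of Chebotarev and Brauer--Nesbitt,
\[
\overline\rho_\pi^{\,\mathrm{ss}}=1\oplus\omega\oplus\dotsb\oplus\omega^{n-1}.
\]
Choose $\gamma\in\Gamma_E$ such that $\omega(\gamma)$ generates $\F_\ell^\times$. The values $\omega(\gamma)^i$ for $0\leq i\leq n-1$ are distinct.

\smallskip
\textbf{Step 1:} $\rho_\pi$ is a sum of characters.

Suppose that $\rho$ is an irreducible summand of dimension at least $2$. Realize it over a finite extension of $\Q_\ell$, with ring of integers $\OO$ and uniformizer $\varpi$. Let $j\in[0,n-1]$ be the largest exponent such that $\omega^j$ occurs in its reduction. By Hensel's lemma, $\rho(\gamma)$ has an eigenvector $e$ whose eigenvalue reduces to $\omega(\gamma)^j$. As $\rho$ is irreducible, $L=\OO[\Gamma_E]\,e$ is a lattice.

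The image of $e$ generates each non-zero quotient of $L/\varpi L$. So each such quotient has $\omega^j$ as a constituent. All constituents of $L/\varpi L$ have dimension one, so it has a quotient $W$ of dimension $2$. The constituents of $W$ are $\omega^j$ and some $\omega^i$ with $i<j$, and $\omega^i$ is not a quotient of $W$. Thus we have a non-split extension
\[
0\longrightarrow\omega^i\longrightarrow W\longrightarrow\omega^j\longrightarrow0.
\]
Its class is a non-zero element of $H^1(E,\F_\ell(i-j))\otimes\OO/\varpi$. This class is unramified outside $\Sigma\cup\{\ell\}$, and it is trivial above $\ell$ by lemma \ref{lem:FL}(2). This contradicts lemma \ref{lem:selmer}.

\smallskip
\textbf{Step 2:} Conclusion.

We can now write $\rho_\pi=\bigoplus_{i=0}^{n-1}\eta_i\varepsilon^i$, where each character $\eta_i$ has trivial reduction. By lemma \ref{lem:FL}(1), the $\eta_i$ are unramified above $\ell$. By class field theory they have finite order.

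Choose a prime $r\notin\Sigma\cup\{\ell\}$ which splits completely in the extension of $E$ cut out by the $\eta_i$. For each $w\mid r$, the unramified representation $\pi_w$ has the Satake parameters of the trivial representation, so it is trivial. Hence $\bG^{\mathrm{der}}(\Q_r)$ acts trivially on $\pi$. This group is not compact, and $\bG^{\mathrm{der}}$ is simply connected and $\Q$-simple. By strong approximation, the automorphic forms in $\pi$ are invariant under $\bG^{\mathrm{der}}(\A)$. So $\pi$ is one-dimensional.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:B}]
Take $p$ and $\m$ as in \S\ref{ss:aux}. By proposition \ref{prop:nocong}, proposition \ref{prop:integral} applies to $\m$. The isomorphism which it provides also commutes with the spherical Hecke operators at $p$. Localizing it further at $\m_0$ proves the theorem.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $X$ be a connected component of $\Sh_K$. The top Chern class of $\Flag$ is $N$ times the class of a point. So in degree $2d$, the map of theorem \ref{thm:B} is multiplication by $\pm\chi(X)/N$, and the conclusion fails whenever $\ell$ divides this number. By Prasad's volume formula \cite{Pra}, it equals
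\[
\prod_{k=2}^nL(1-k,\eta_{E/E_0}^k)
\]
up to elementary factors and local factors at $S$, where $\eta_{E/E_0}$ is the quadratic character. Thus primes dividing generalized Bernoulli numbers have to be excluded. We do not know whether every part of (R1) is needed.
\end{remark}

\end{document}
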